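\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{setup}[theo]{Setting}
\newtheorem{exam}[theo]{Example}
\newtheorem{step}{Step}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Dbar}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Eb}{\overline{\mathcal{E}}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Extension of K\"ahler fibrations]
{Bishop and Thullen type extension theorems \\ for K\"ahler fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

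\begin{abstract}
Let $f\colon X\to Y\setminus Z$ be a proper holomorphic fibration given only outside an analytic subset $Z$ of the base. When $Y$ is projective, we prove that $f$ extends to a projective morphism over $Y$ if and only if $X$ carries a Hodge metric which dominates a metric of $Y$, has finite volume, and has scalar curvature with integrable negative part. We also prove a local version. When $Z$ has codimension at least two, we show that any Hodge metric suffices, and that every Moishezon fibration with K\"ahler total space extends bimeromorphically. One of the tools is a coherence theorem for $L^2$-direct images of adjoint bundles across $Z$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec-1}

The analytic study of direct images of adjoint bundles began with Berndtsson's curvature formula \cite{Ber09}. Their canonical $L^2$-metrics are now known to be singular Griffiths semi-positive \cite{PT18, HPS18, Wan21} and singular Nakano semi-positive \cite{IMW24}, and higher direct images have recently been treated as well \cite{QZZ26, Wat26}. This theory describes a family near its degenerate fibers, provided that those fibers are there. The same proviso underlies semistable reduction and the relative minimal model program. A holomorphic family over a punctured disc, however, need not have a limit fiber of any kind.

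For subvarieties of a given manifold, the existence of limits is decided by two classical theorems. Bishop's theorem \cite{Bis64} says that a subvariety extends across an analytic set exactly when its volume is locally finite. The Thullen--Remmert--Stein theorem says that no condition is needed when that set is small. We use the positivity of direct images to prove the corresponding theorems for abstract fibrations, for which no ambient space is given.

A \textit{fibration} is a proper surjective holomorphic map with connected fibers between connected complex manifolds. A \textit{Hodge metric} is a K\"ahler form which is the Chern form of a smooth Hermitian line bundle $(L,h)$. Throughout, $Y$ is a connected complex manifold of dimension $m\geq1$ and $Z\subsetneq Y$ is a closed analytic subset. The general fibers have dimension $n\geq1$, and $N:=n+m$. The superscripts $\pm$ denote positive and negative parts.

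\begin{theo}\label{thm-global}
Let $Y$ be a projective manifold with a K\"ahler form $\omega_Y$, and let $f\colon X\to Y\setminus Z$ be a fibration. Then the following are equivalent$:$
\smallskip

$(1)$ The fibration $f$ has a projective extension over $Y$ in the sense of Definition \ref{def-ext}. In particular, $X$ is quasi-projective and $f$ is algebraic.

$(2)$ There exists a Hodge metric $\omega\geq f^*\omega_Y$ on $X$ such that
$$
\int_X\omega^N<\infty \quad\text{and}\quad \int_X\Scal(\omega)^-\,\omega^N<\infty .
$$
\end{theo}

The metric is not assumed to be complete, and no pointwise bound is imposed on its curvature. Nor do we assume that $X$ has finite topological type or that the singular fibers lie over an algebraic set. These properties are part of the conclusion.

The next theorem is the local version. For $m=1$, and in particular over a punctured disc, its two integrals are again the volume and the total negative scalar curvature.

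\begin{theo}\label{thm-local}
Let $(Y,\omega_Y)$ be a K\"ahler manifold and $f\colon X\to Y\setminus Z$ be a fibration. Let $\omega\geq f^*\omega_Y$ be a Hodge metric on $X$, and put $\Omega:=\omega^n\wedge f^*\omega_Y^{m-1}$. Assume that
$$
\int_{f^{-1}(K)}\omega\wedge\Omega<\infty \quad\text{and}\quad
\int_{f^{-1}(K)}(\Ric(\omega)\wedge\Omega)^-<\infty
$$
for every compact set $K\subset Y$. Then $f$ has a projective extension over $Y$.

Conversely, if $f$ has a projective extension, then such a metric exists over a neighborhood of each point of $Y$.
\end{theo}

When the missing part of the base is small, both integrability conditions can be dropped.

\begin{theo}\label{thm-thullen}
Let $Y^\circ\subset Y$ be an open set which contains $Y\setminus Z$ and meets every $(m-1)$-dimensional irreducible component of $Z$ $($for instance, $Y^\circ=Y\setminus Z$ with $\operatorname{codim}Z\geq2)$. Let $f\colon X\to Y^\circ$ be a fibration. Then the following hold$:$
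\smallskip

$(1)$ If $X$ has a Hodge metric, then $f$ has a projective extension over $Y$.

$(2)$ If $X$ is K\"ahler and $f$ is Moishezon, then $f$ has a projective bimeromorphic extension over $Y$.
\end{theo}

In Theorems \ref{thm-global}, \ref{thm-local} and \ref{thm-thullen} (1), the extension can be chosen so that the line bundle $L$ of the Hodge metric also extends. Appendix \ref{appendix} shows that neither integral in Theorem \ref{thm-global} can be omitted. It also shows that Theorem \ref{thm-thullen} (2) fails without the K\"ahler assumption, even for $\PP^1$-bundles, and that its conclusion cannot be made biholomorphic.

Let us compare these theorems with earlier work. Shiffman \cite{Shi72} proved that semi-positive line bundles extend across analytic sets of codimension two. Siu \cite{Siu72} announced the Thullen type theorem for smooth semi-positive vector bundles, and a recent treatment for Nakano semi-positive bundles is \cite{DI26}. Theorem \ref{thm-thullen} is a non-linear counterpart of these results, in which the fibers may be singular and may jump in dimension.

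Theorem \ref{thm-global} belongs to the line of compactification theorems that runs from Huber \cite{Hub57} to Demailly \cite{Dem85}, Nadel--Tsuji \cite{NT88} and Mok--Zhong \cite{MZ89}. Those theorems need no fibration, but in higher dimension they use completeness or a special exhaustion, together with pointwise conditions on the Ricci curvature. Our two integrals are the analytic counterparts of the numbers $L^N$ and $K_X\cdot L^{N-1}$, which bound polarized manifolds by the theorem of Koll\'ar--Matsusaka \cite{KM83}. We are not aware of an earlier necessary and sufficient condition of this kind for the extension of a fibration.

The proofs combine two metrics of opposite curvature on a direct image. The $L^2$-metric is positively curved, and it produces sections with controlled growth along $Z$. The geometric mean along the fibers (the Mahler measure) is negatively curved up to an explicit term, and it forces the relations among these sections to be meromorphic. We obtain in this way a version of Grauert's coherence theorem for the non-proper map $X\to Y$ (Theorem \ref{thm-coherent}) and a criterion for images to have analytic closure (Theorem \ref{thm-closure}).

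Several ingredients are borrowed. Extension of a sheaf by its $L^2$-sections is the method of \cite{Siu72, DI26}, and the use of Krull's lemma follows Nadel \cite{Nad90}. The determinant section on a fiber product goes back to Viehweg \cite{Vie83}. Integration of plurisubharmonic (psh) functions over cycles is the method of Varouchas \cite{Var89}.

We record two applications. The first is immediate from Theorem \ref{thm-thullen} (1). The second shows that for fibers of general type neither a polarization nor a volume bound is needed.

\begin{cor}\label{cor-qp}
Let $Y$ be projective and $\operatorname{codim}Z\geq2$. Then every complex manifold with a positive line bundle and a fibration onto $Y\setminus Z$ is quasi-projective.
\end{cor}

\begin{cor}\label{cor-gt}
Let $(Y,\omega_Y)$ be a K\"ahler manifold and $f\colon X\to Y\setminus Z$ be a fibration whose general fibers are of general type. Assume that $X$ has a K\"ahler form $\omega\geq f^*\omega_Y$ such that $(\Ric(\omega)\wedge\omega^n\wedge f^*\omega_Y^{m-1})^-$ is integrable on $f^{-1}(K)$ for every compact set $K\subset Y$. Then $f$ has a projective bimeromorphic extension over $Y$.
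\end{cor}

Our method uses sections of line bundles. It does not decide whether Theorem \ref{thm-thullen} (2) has an analogue for K\"ahler fibrations which are not Moishezon.

\subsection*{Organization of the paper}
Section \ref{Sec-2} contains the definitions, the known results that we use, and three lemmas. The first half of Section \ref{Sec-3} proves the coherence theorem, the criterion for analytic closure, and a mass estimate. The second half deduces Theorems \ref{thm-global}--\ref{thm-thullen}. Corollary \ref{cor-gt} is proved in Section \ref{Sec-4}, and the examples are in Appendix \ref{appendix}.

\section{Preliminaries}\label{Sec-2}

We put $dd^c:=\frac{\sqrt{-1}}{2\pi}\partial\Dbar$ and write $c_1(L,h)$ for the curvature current. We normalize $\Ric(\omega)$ to represent $c_1(X)$, and $\Scal(\omega)$ is its trace. A locally integrable function which is (pluri)subharmonic as a distribution is identified with its upper semi-continuous representative. A current on $Y\setminus Z$ has \textit{finite mass along $Z$} if every point of $Z$ has a neighborhood $U$ such that the mass on $U\setminus Z$ is finite.

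\begin{defi}\label{def-ext}
Let $Y\setminus Z\subset Y^\circ\subset Y$ be open and $f\colon X\to Y^\circ$ be a fibration.

(1) An \textit{extension} (resp.\,\textit{bimeromorphic extension}) of $f$ is a proper holomorphic map $\bar f\colon\overline X\to Y$ from an irreducible normal complex space such that $\bar f^{-1}(Y^\circ)$ is biholomorphic (resp.\,bimeromorphic) to $X$ over $Y^\circ$. It is \textit{projective} if $\overline X$ has an $\bar f$-ample line bundle.

(2) The fibration $f$ is \textit{Moishezon} if there is a line bundle $M$ on $X$ such that $X\dashrightarrow\PP(f_*M)$ is bimeromorphic onto its image.
\end{defi}

Let $f\colon X\to W$ be a fibration, $(L,h)$ be a singular Hermitian line bundle on $X$, and $dV$ be a smooth volume form on $W$. An $L$-valued $(N,0)$-form $s$ determines the measure $\{s,s\}_h:=\sqrt{-1}^{N^2}s\wedge\bar s\,h$. The \textit{canonical $L^2$-metric} $H$ on
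$$
\E:=f_*(\OO_X(K_X+L)\otimes\I(h))
$$
is characterized almost everywhere by $f_*\{s,s\}_h=|s|_H^2\,dV$.

\begin{theo}\label{thm-known}
Assume that $X$ is K\"ahler and that $c_1(L,h)\geq f^*\theta$ for a smooth real $(1,1)$-form $\theta$ on $W$.

$(1)$ \textup{(\cite{HPS18, Wan21})} If $\theta=0$ and $dV$ is the Lebesgue measure of a coordinate system, then $H$ is Griffiths semi-positive. In particular, $H$ is locally bounded below by a smooth metric where $\E$ is locally free, and $\det H$ extends to a semi-positively curved singular metric on the line bundle $\det\E$.

$(2)$ \textup{(\cite[Theorem 3.2]{IMW24}, cf.\,\cite{Dem82})} Assume that $W$ is Stein and $\E$ is locally free. Let $\psi$ be a smooth function and $\beta$ be a K\"ahler form on $W$ with $\theta+dd^c\psi\geq\beta$. Then every $\Dbar$-closed $\E$-valued $(0,1)$-form $\alpha$ with $\int_W|\alpha|^2_{H,\beta}e^{-\psi}dV<\infty$ can be written as $\alpha=\Dbar u$ with $\int_W|u|_H^2e^{-\psi}dV<\infty$.
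\end{theo}

\begin{theo}\label{thm-current}
Let $A$ be a proper closed analytic subset of a domain $U\subset\C^m$.

$(1)$ \textup{(Skoda \cite{Sko82})} If a closed positive current on $U\setminus A$ has finite mass along $A$, then its extension by zero is closed.

$(2)$ \textup{(Siu \cite{Siu74})} Let $U^\circ\supset U\setminus A$ be an open subset of $U$ meeting every $(m-1)$-dimensional irreducible component of $A$. Then every closed positive $(1,1)$-current on $U^\circ$ extends to a closed positive current on $U$.
\end{theo}

\begin{theo}[Takayama \cite{Tak97}]\label{thm-free}
Let $f$ be a projective morphism from an $N$-dimensional complex manifold $X$ to a complex space, and let $L$ be $f$-ample. Then $f^*f_*\OO_X(K_X+kL)\to\OO_X(K_X+kL)$ is surjective for every $k>N(N+1)/2$.
\end{theo}

We shall often use the fact that a psh function which is locally bounded above near a proper analytic subset extends across it. The same holds for subharmonic functions on a K\"ahler manifold, since $\log|g|$ is subharmonic for holomorphic $g$.

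\begin{lemm}\label{lem-growth}
Let $U\subset\C^m$ be a domain, $0\not\equiv g\in\OO(U)$, and $U^*:=\{g\neq0\}$.

$(1)$ Let $v$ be psh on $U^*$ with $e^v\in L^1_{\rm loc}(U)$. Then $v+m\log|g|^2$ extends to a psh function on $U$. The same statement holds for functions subharmonic with respect to a K\"ahler metric on $U$.

$(2)$ Let $\phi$ be meromorphic on $U^*$ with $\log|\phi|^2=v_1-v_0$ almost everywhere, where $v_0,v_1$ are psh on $U$. If $b\in\OO(U)$ satisfies $|b|^2e^{-v_0}\in L^1_{\rm loc}(U)$, then $b\phi$ extends holomorphically to $U$. If $U$ is a ball, such a function $b\not\equiv0$ exists.
\end{lemm}

\begin{proof}
(1) Apply the mean value inequality to the subharmonic function $e^v$ on the ball of radius $\frac12\operatorname{dist}(t,\{g=0\})$ centered at $t$. Near any zero of $g$, it gives
$$
e^{v(t)}\leq C\operatorname{dist}(t,\{g=0\})^{-2m}\leq C'|g(t)|^{-2m}.
$$
Hence $v+m\log|g|^2$ is locally bounded above on $U$.

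(2) The function $|b\phi|^2=|b|^2e^{-v_0}e^{v_1}$ is locally integrable on $U$. Thus $b\phi$ has no poles on $U^*$ and extends across $\{g=0\}$. The last assertion is the H\"ormander--Bombieri--Skoda theorem (see \cite[Chapter VIII]{Dem-book}).
\end{proof}

\begin{lemm}\label{lem-propagate}
Let $Y^\circ$ be as in Theorem \ref{thm-thullen}. Let $\{U_i\}$ be an open cover of $Y$ and $T_i$ be closed positive $(1,1)$-currents on $U_i\cap Y^\circ$. Assume that every point of $U_i\cap U_j$ has a neighborhood $U$ such that $T_j-T_i=dd^cu$ on $U\setminus Z$ for a bounded function $u$. Then every $T_i$ has finite mass along $Z$.
\end{lemm}

\begin{proof}
Suppose that $T_i$ has finite mass near $y\in U_i\cap U_j$. By Theorem \ref{thm-current} (1), we have $T_i=dd^c\tau$ outside $Z$ for a psh function $\tau$ near $y$. Then $\tau+u$ is a psh potential of $T_j$ outside $Z$ which is bounded above. It extends across $Z$, so $T_j$ has finite mass near $y$. Thus the set $Y'$ of points near which the mass is finite is well defined. It is open and contains $Y^\circ$.

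Let $P\subset U_i$ be a coordinate polydisc such that $P\cap Z$ is a coordinate hyperplane meeting $Y'$. The extension by zero of $T_i|_{P\setminus Z}$ is closed on $P\cap Y'$, so Theorem \ref{thm-current} (2) gives $P\subset Y'$. Hence $Y'$ contains every $(m-1)$-dimensional connected component of $Z_{\rm reg}$. The rest of $Z$ lies in an analytic set of codimension at least two, and Theorem \ref{thm-current} (2) gives $Y'=Y$.
\end{proof}

Let $f\colon X\to W$ be a fibration and $\omega$ be a K\"ahler form on $X$. The volume $V:=\int_{X_y}\omega^n$ does not depend on the regular value $y$. Over the set $W_0$ of regular values, the $r$-fold fiber product $X^{(r)}$ is a connected manifold, with projections $\pr_j$ to $X$. For $F\in L^1_{\rm loc}(X^{(r)})$, we define the fiberwise mean
$$
\langle F\rangle(y):=\frac1{V^r}\int_{X_y^r}F\;\pr_1^*\omega^n\wedge\cdots\wedge\pr_r^*\omega^n .
$$
For sections $e=(e_1,\dots,e_r)$ of a line bundle $M$ on $X$, we put
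$$
D_e(x_1,\dots,x_r):=\det\big(e_i(x_j)\big).
$$
This is a section of $\bigotimes_j\pr_j^*M$ on $X^{(r)}$. By generic base change, $D_e\not\equiv0$ if and only if the $e_i$ are generically independent as sections of $f_*M$.

\begin{lemm}\label{lem-mean}
If $dd^cF\geq-\sum_j\pr_j^*\eta$ for a real $(1,1)$-current $\eta$ on $X$, then
$$
dd^c\langle F\rangle\geq-\frac rV\,f_*(\eta\wedge\omega^n)\quad\text{on }W_0 .
$$
\end{lemm}

\begin{proof}
Multiply the inequality by the closed strongly positive form $\bigwedge_l\pr_l^*\omega^n$ and push it forward to $W_0$. The $j$-th term on the right is computed by pushing forward by $\pr_j$ first, which gives $V^{r-1}\eta\wedge\omega^n$.
\end{proof}

\section{Proof of the main results}\label{Sec-3}

We first prove Theorems \ref{thm-coherent}, \ref{thm-closure} and \ref{thm-mass} under Setting \ref{setup}. The results stated in Section \ref{Sec-1} are then obtained by combining them.

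\begin{setup}\label{setup}
We fix the following data:
\begin{itemize}
\item an open set $Y^\circ$ with $Y\setminus Z\subset Y^\circ\subset Y$, and a smooth volume form $dV$ on $Y$;
\item a fibration $f\colon X\to Y^\circ$ and a K\"ahler form $\omega$ on $X$;
\item a singular Hermitian line bundle $(L,h)$ on $X$ with $c_1(L,h)\geq f^*\theta$, where $\theta$ is a smooth real $(1,1)$-form on the whole of $Y$.
\end{itemize}
Let $(\E,H)$ be the direct image on $Y^\circ$ defined in Section \ref{Sec-2}. Let $r$ be its rank and put $T:=c_1(\det\E,\det H)$. We define the \textit{$L^2$-direct image} $\Eb$ on $Y$ by
$$
\Eb(U):=\Big\{s\in H^0(f^{-1}(U),K_X+L)\ \Big|\ \int_{f^{-1}(K)}\{s,s\}_h<\infty\text{ for all compact }K\subset U\Big\}.
$$
It is a torsion-free $\OO_Y$-module, and $\Eb|_{Y^\circ}=\E$ since $f$ is proper.
\end{setup}

By a \textit{small ball} we mean a ball $U$, relatively compact in a chart of $Y$ with coordinates $t$, on which $Z$ is contained in the zero set of a holomorphic function $g\not\equiv0$ with $|g|\leq1$. Over $U$, we may replace $h$ by $he^{-C|t|^2}$ and $dV$ by the Lebesgue measure. This leaves $\Eb$ unchanged and changes $T$ by a smooth closed form on $U$. We can thus arrange that $\theta=dd^c|t|^2$ and $T\geq0$, and we then say that the data are \textit{normalized} on $U$.

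\begin{lemm}\label{lem-approx}
Let $U$ be a small ball, or let $U=Y$ be projective. Let $\psi$ be a function on $U$ which is bounded above and smooth outside a proper analytic subset. Assume that $\theta+dd^c\psi\geq\beta$ outside this subset, for a K\"ahler form $\beta$ on $U$. Let $\chi\in C_c^\infty(U)$ be such that $\psi$ is bounded on the support of $d\chi$, and let $s$ be a section of $\Eb$ near the support of $\chi$. Then there exists $\sigma\in\Eb(U)$ with
$$
\int_U|\sigma-\chi s|_H^2\,e^{-\psi}\,dV<\infty .
$$
\end{lemm}

\begin{proof}
Remove from $U$ a hypersurface (an ample one if $U=Y$) containing $Z$ and the singularities of $\psi$. From the resulting Stein manifold, remove a hypersurface outside which $\E$ is locally free. On the remaining Stein manifold $W$, solve $\Dbar u=\Dbar\chi\cdot s$ by Theorem \ref{thm-known} (2). Then $\sigma:=\chi s-u$ is a holomorphic section of $K_X+L$ on $f^{-1}(W)$ with $\int\{\sigma,\sigma\}_h<\infty$. Since $h$ is locally bounded below, $\sigma$ extends across the inverse images of the two hypersurfaces in turn.
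\end{proof}

\begin{theo}\label{thm-coherent}
Under Setting \ref{setup}, assume that $T$ has finite mass along $Z$. Then $\Eb$ is a coherent sheaf on $Y$.
\end{theo}

\begin{proof}
We may assume that $r\geq1$. We work on a small ball $U$ on which the data are normalized. By Theorem \ref{thm-current} (1), after shrinking $U$, there is a psh function $\tau\leq0$ on $U$ with $dd^c\tau=T$ on $U\setminus Z$. Let $\mathcal F\subset\Eb|_U$ be the subsheaf generated by $\Eb(U)$. We show in three steps that $\mathcal F$ is coherent and equal to $\Eb|_U$.

\setcounter{step}{0}
\begin{step}[Approximation of germs]\label{step-approx}
Let $z\in U$, $s\in\Eb_z$ and $q\geq1$. Apply Lemma \ref{lem-approx} with $\psi=q\log|t-z|^2$ and a cut-off function equal to $1$ near $z$. We obtain $\sigma\in\Eb(U)$ such that
\begin{equation}\label{eq-approx}
|s-\sigma|_H^2\,|t-z|^{-2q}\ \text{ is integrable near }z.
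\end{equation}
Suppose that $z\notin Z$, that $\E$ is locally free at $z$, and that $q=m$. Then the lower bound for $H$ gives $\sigma(z)=s(z)$. We can therefore fix generically independent sections $s_1,\dots,s_r\in\Eb(U)$.
\end{step}

\begin{step}[Embedding into a free sheaf]\label{step-embed}
Let $e=(e_1,\dots,e_r)$ be generically independent sections of $\Eb$ on a domain $U'\subset U$, and put $\ell(e):=\log\det(H(e_i,e_j))+\tau$. On $U'\setminus Z$, the current $dd^c\ell(e)$ is the divisor of the section $e_1\wedge\cdots\wedge e_r$ of $\det\E$. Hence $\ell(e)$ is psh there. Hadamard's inequality gives
$$
e^{\ell(e)/r}\leq\prod_i|e_i|_H^{2/r}\in L^1_{\rm loc}(U').
$$
By Lemma \ref{lem-growth} (1), the function $v(e):=\ell(e)+mr\log|g|^2$ is psh on $U'$, and
\begin{equation}\label{eq-hadamard}
e^{v(e)/r}\leq\prod_i|e_i|_H^{2/r}.
\end{equation}
Put $v_0:=v(s_1,\dots,s_r)$, and fix $0\not\equiv b\in\OO(U)$ with $|b|^2e^{-v_0}\in L^1_{\rm loc}(U)$.

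Any $s\in\Eb(U')$ can be written as $s=\sum_i\phi_is_i$ with $\phi_i$ meromorphic on $U'\setminus Z$. If $\phi_i\not\equiv0$, then Cramer's rule gives
\begin{equation}\label{eq-cramer}
\log|\phi_i|^2=v_i-v_0,\quad\text{where }v_i:=v(s_1,\dots,s_{i-1},s,s_{i+1},\dots,s_r).
\end{equation}
By Lemma \ref{lem-growth} (2), each $b\phi_i$ is holomorphic on $U'$. Thus $s\mapsto(b\phi_i)_i$ defines an injective morphism $\iota\colon\Eb|_U\to\OO_U^{\oplus r}$. The subsheaf $\iota(\mathcal F)$ is generated by global sections, so it is coherent by the strong Noetherian property.
\end{step}

\begin{step}[Comparison of stalks]
Let $s\in\Eb_z$ be such that $|s|_H^2|t-z|^{-2q}$ is integrable near $z$, where $q>mr+m$. Let $\phi_i$ and $v_i$ be as in \eqref{eq-cramer}. For $t$ near $z$, let $B_t$ be the ball of radius $2|t-z|$ centered at $z$. The mean value inequality, \eqref{eq-hadamard} and H\"older's inequality yield
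$$
e^{v_i(t)/r}\leq\frac C{|t-z|^{2m}}\int_{B_t}e^{v_i/r}\,dV
\leq\frac{C'}{|t-z|^{2m}}\Big(\int_{B_t}|s|_H^2\,dV\Big)^{1/r}
\leq C''|t-z|^{2q/r-2m}.
$$
Since $|b\phi_i|^2=|b|^2e^{-v_0}e^{v_i}$, the function $|b\phi_i|^2|t-z|^{-2(q-mr)}$ is integrable near $z$. Hence $b\phi_i\in\mathfrak m_z^{q-mr-m}$.

Applying this to the germs $s-\sigma$ in \eqref{eq-approx}, we get
$$
\iota(\Eb_z)\subset\iota(\mathcal F_z)+\mathfrak m_z^l\,\OO_z^{\oplus r}\quad\text{for all }l .
$$
Krull's intersection theorem gives $\Eb_z=\mathcal F_z$. \qedhere
\end{step}
\end{proof}

Theorem \ref{thm-coherent} provides an ambient space $\PP(\Eb)$ over $Y$. We next need to know that the image of $X$ has analytic closure in it. Let $U\subset Y$ be open, and let $s=(s_0,\dots,s_p)$ be sections of a line bundle $M$ on $f^{-1}(U)$ whose common zero set is nowhere dense. In local trivializations of $M$, we put
$$
|s|^2:=\sum_i|s_i|^2\quad\text{and}\quad\Theta_s:=dd^c\log|s|^2 .
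$$
Then $\Theta_s$ is a well-defined closed positive current. We say that $s$ has \textit{finite energy} if the closed positive $(1,1)$-current $f_*(\Theta_s\wedge\omega^n)$ has finite mass along $Z$.

\begin{theo}\label{thm-closure}
Assume that $s$ has finite energy. Let $A\subset(U\setminus Z)\times\PP^p$ be the image of the meromorphic map $(f,s)$ over $U\setminus Z$. Then the closure of $A$ in $U\times\PP^p$ is analytic.
\end{theo}

\begin{proof}
We may assume that $U$ is a small ball. Then $f^{-1}(U\setminus Z)$ is connected, so $A$ is an irreducible closed analytic subset of $(U\setminus Z)\times\PP^p$. Take a psh function $\tau$ on $U$ with $dd^c\tau=V^{-1}f_*(\Theta_s\wedge\omega^n)$ on $U\setminus Z$.

For general $y$, the fiber $A_y$ is the irreducible projective variety $\overline{s(X_y)}$, and its degree $d$ does not depend on $y$. The monomials $s^\alpha$ of degree $d$ generate a subsheaf of $f_*M^{\otimes d}$, of rank $l$ say. Choose generically independent monomials $e=(s^{\alpha_1},\dots,s^{\alpha_l})$, and write
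$$
s^\alpha=\sum_i\phi_{\alpha i}\,s^{\alpha_i}
$$
with $\phi_{\alpha i}$ meromorphic on $U\setminus Z$.

For any generically independent $l$-tuple $e'$ of monomials of degree $d$, consider on $X^{(l)}$ the function
$$
F_{e'}:=\log\frac{|D_{e'}(x_1,\dots,x_l)|^2}{\prod_j|s(x_j)|^{2d}} .
$$
It satisfies $F_{e'}\leq2\log l!$ and $dd^cF_{e'}\geq-d\sum_j\pr_j^*\Theta_s$. By Lemma \ref{lem-mean}, the function
$$
v(e'):=\langle F_{e'}\rangle+ld\,\tau
$$
is psh on the set of regular values of $f$ in $U\setminus Z$. It is locally bounded above on $U$. It therefore extends to a psh function, first across the critical values and then across $Z$.

If $\phi_{\alpha i}\not\equiv0$, then $\log|\phi_{\alpha i}|^2=v(e')-v(e)$, where $e'$ is obtained from $e$ by replacing $s^{\alpha_i}$ with $s^\alpha$. By Lemma \ref{lem-growth} (2), there is $0\not\equiv b\in\OO(U)$ such that all the $b\phi_{\alpha i}$ are holomorphic on $U$. The equations
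$$
b\,z^\alpha=\sum_ib\phi_{\alpha i}\,z^{\alpha_i}\qquad(|\alpha|=d)
$$
define an analytic subset $B\subset U\times\PP^p$ containing $A$.

For general $y$, these equations span all the forms of degree $d$ vanishing on $A_y$. A projective variety of degree $d$ is cut out set-theoretically by such forms. Hence $A=B$ over a non-empty open subset of $U\setminus Z$. An irreducible component $B'$ of $B$ containing $A$ therefore has the same dimension as $A$. Since $B'\setminus(Z\times\PP^p)$ is irreducible, it is equal to $A$. Thus $B'$ is the closure of $A$.
\end{proof}

The next theorem derives the hypotheses of Theorems \ref{thm-coherent} and \ref{thm-closure} from a curvature integral.

\begin{theo}\label{thm-mass}
Under Setting \ref{setup}, let $Y^\circ=Y\setminus Z$ and $\omega\geq f^*\omega_Y$ for a K\"ahler form $\omega_Y$ on $Y$. Write $h=h_0e^{-\varphi}$ with $h_0$ smooth, and put $\eta:=c_1(L,h_0)-\Ric(\omega)$ and $\Omega:=\omega^n\wedge f^*\omega_Y^{m-1}$. Assume that, for every compact set $K\subset Y$,
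\begin{itemize}
\item[$(a)$] the form $(\eta\wedge\Omega)^+$ is integrable on $f^{-1}(K)$$;$
\item[$(b)$] the function $y\mapsto\int_{X_y}\varphi\,\omega^n$ is essentially bounded above on $K$.
\end{itemize}
Then $T$ has finite mass along $Z$, and every finite system of non-zero local sections of $\Eb$ has finite energy.
\end{theo}

\begin{proof}
We work on a small ball $U$ and normalize the data, multiplying $h_0$ by the same factor as $h$. This preserves $(a)$ and $(b)$. Put $\Delta u:=dd^cu\wedge\omega_Y^{m-1}$. By $(a)$, the measure $\nu:=V^{-1}f_*((\eta\wedge\Omega)^+)$ is finite on $U$. Let $G\geq0$ be its Green potential on $U$, so that $\Delta G=-\nu$.

We write $\|\cdot\|$ for the pointwise norm on $K_X+L$ given by $\omega$ and $h_0$. Its Chern form is $\eta$. Since $\omega^N\geq\omega^n\wedge f^*\omega_Y^m$, there is a constant $c>0$ such that
\begin{equation}\label{eq-lower}
|s|_H^2(y)\geq c\int_{X_y}\|s\|^2e^{-\varphi}\,\omega^n\quad\text{for almost all }y\in U.
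\end{equation}

\setcounter{step}{0}
\begin{step}[The mass of $T$]
Let $W\subset U\setminus Z$ be the locus where $\E$ is locally free, and let $e=(e_1,\dots,e_r)$ be a local frame of $\E|_W$. By \eqref{eq-lower} and the integral formula for Gram determinants,
$$
\det(H(e_i,e_j))\geq\frac{(cV)^r}{r!}\Big\langle\|D_e\|^2e^{-\sum_j\pr_j^*\varphi}\Big\rangle .
$$
Put $v(e):=\langle\log\|D_e\|^2\rangle$. Jensen's inequality and $(b)$ give
\begin{equation}\label{eq-sandwich}
\log\det(H(e_i,e_j))\geq v(e)-C,
\end{equation}
where $C$ depends only on $U$. By Lemma \ref{lem-mean}, we have $\Delta v(e)\geq-r\nu$ on the set of regular values. Thus $v(e)-rG$ is subharmonic there. It is locally bounded above on the domain of $e$, so it is subharmonic on all of that domain.

The function
$$
w:=\log\det(H(e_i,e_j))-\big(v(e)-rG\big)
$$
does not depend on the frame $e$, and so it is defined on $W$. It satisfies
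$$
\Delta w\leq-T\wedge\omega_Y^{m-1}\leq0,
$$
and $w\geq-C$ by \eqref{eq-sandwich}. Hence $w$ extends to a superharmonic function, first on $U\setminus Z$ and then on $U$. Its Riesz measure is locally finite on $U$ and dominates the trace measure of $T$ on $W$. The current $T$ has no mass on $(U\setminus Z)\setminus W$, which has codimension at least two. This proves the first assertion.
\end{step}

\begin{step}[The energy of sections]
Let $s_0,\dots,s_p\in\Eb(U)$ be non-zero, and put
$$
u:=V^{-1}f_*\Big(\log\Big(\sum_i\|s_i\|^2\Big)\,\omega^n\Big)\in L^1_{\rm loc}(U\setminus Z).
$$
We have $dd^cu=V^{-1}f_*((\Theta_s-\eta)\wedge\omega^n)$, and hence
\begin{equation}\label{eq-energy}
\Delta(u-G)\geq V^{-1}f_*(\Theta_s\wedge\omega^n)\wedge\omega_Y^{m-1}\geq0\quad\text{on }U\setminus Z.
\end{equation}
Jensen's inequality, $(b)$ and \eqref{eq-lower} give
$$
e^{u-G}\leq e^u\leq C\sum_i|s_i|_H^2\in L^1_{\rm loc}(U).
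$$
By Lemma \ref{lem-growth} (1), the function $u-G+m\log|g|^2$ is subharmonic on $U$. Its Riesz measure is locally finite and dominates the middle term of \eqref{eq-energy}. \qedhere
\end{step}
\end{proof}

We now turn to the main theorems. Suppose that $\omega=c_1(L,h)$ is a Hodge metric. Then $L$ is $f$-ample. Fix a regular value $y_0$ of $f$. We call an integer $k$ \textit{large} if $k-1>N(N+1)/2$ and the germs at $y_0$ of $f_*\OO_X(K_X+kL)$ embed $X_{y_0}$. All but finitely many positive integers are large.

\begin{lemm}\label{lem-glue}
Let $k$ be large. For $j=k,k+1$, let $\mathcal A_j$ be a coherent sheaf on $Y$ with a morphism $\mathcal A_j|_{Y^\circ}\to f_*\OO_X(K_X+jL)$. Assume the following$:$
\begin{itemize}
\item[$(1)$] The induced morphisms $f^*\mathcal A_j\to\OO_X(K_X+jL)$ are surjective.
\item[$(2)$] The germs of $\mathcal A_k$ at $y_0$ embed $X_{y_0}$.
\item[$(3)$] Near each point of $Y$, the sheaves $\mathcal A_j$ have generators of finite energy.
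\end{itemize}
Then $f$ has a projective extension to which $L$ extends.
\end{lemm}

\begin{proof}
By (1), we have a holomorphic map $\Phi\colon X\to\PP(\mathcal A_k)\times_Y\PP(\mathcal A_{k+1})$, which is proper over $Y^\circ$. By Theorem \ref{thm-free}, the bundle $K_X+kL=(K_X+(k-1)L)+L$ is $f$-ample, so $\Phi$ has finite fibers. By (2), the map $\Phi$ is injective over a neighborhood of $y_0$. Thus $X$ is the normalization of $A:=\Phi(X)$.

Let $s$ and $s'$ be local generators as in (3). Under the Segre embedding, $\Phi$ is given by the products $s_is'_l$. These have finite energy, since their current is $\Theta_s+\Theta_{s'}$. By Theorem \ref{thm-closure}, the closure $\overline A$ is analytic. Its normalization is a projective extension of $f$, and the pull-back of $\OO(-1,1)$ extends $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Let $k$ be large and $j\in\{k,k+1\}$. Apply Theorem \ref{thm-mass} to $(jL,h^j)$ with $\varphi=0$. Condition $(a)$ holds because
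$$
(\eta\wedge\Omega)^+\leq j\,\omega\wedge\Omega+(\Ric(\omega)\wedge\Omega)^- .
$$
By Theorems \ref{thm-mass} and \ref{thm-coherent}, the $L^2$-direct image $\mathcal A_j$ of $K_X+jL$ is coherent and its local generators have finite energy. Conditions (1) and (2) of Lemma \ref{lem-glue} follow from Theorem \ref{thm-free} and the choice of $k$. This gives the extension.

Conversely, let $\overline X$ be a projective extension. After shrinking $Y$ around a given point, we may assume that $\overline X\subset P:=Y\times\PP^p$ and that $Y$ has a Hodge metric $\omega'_Y\geq\omega_Y$. Let $\omega$ be the restriction of $\omega'_Y+\omega_{\FS}$ to $X$. The Gauss map embeds $X$ in the Grassmann bundle of $N$-planes in $T_P$. The closure of its image is the Nash modification of $\overline X$, which is an analytic set proper over $Y$. The bundle $T_X$ is the restriction of the tautological Hermitian bundle. Hence $\omega$, $f^*\omega_Y$ and $\Ric(\omega)$ are restrictions of smooth forms on the Grassmann bundle. Analytic sets have locally finite volume, so all products of these forms of top degree are absolutely integrable over compact subsets of $Y$.
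\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
If (1) holds, then $\overline X$ embeds in $Y\times\PP^p$, and the argument just given proves (2).

Assume (2), and write $\omega=c_1(L,h)$. The scalar curvature is the trace of $\Ric(\omega)$ against $\omega^{N-1}$ rather than $\Omega$, so Theorem \ref{thm-mass} does not apply when $m\geq2$. We estimate the energy on $X$ itself instead.

\setcounter{step}{0}
\begin{step}[Sections decaying along $Z$]
Let $\rho:=\sum_i|g_i|^2$, where the $g_i$ are sections of a smooth Hermitian line bundle on $Y$ with common zero set $Z$. Fix a projective embedding of $Y$. For $y\in Y$, define
$$
\psi_y(t):=\log\frac{|t\wedge y|^2}{|t|^2|y|^2}\leq0
$$
in homogeneous coordinates. Since $dd^c\psi_y\geq-\omega_{\FS}$, there is a large $k$ such that
$$
k\omega_Y+dd^c(\log\rho+N\psi_y)\geq\omega_Y\quad\text{for all }y\in Y.
$$
For $j\in\{k,k+1\}$, let $\|\cdot\|$ be the norm on $K_X+jL$ given by $\omega$ and $h$. Let $\mathcal H_j$ be the Hilbert space of holomorphic sections $s$ of $K_X+jL$ with $\int_X\|s\|^2(f^*\rho)^{-1}\omega^N<\infty$.

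Let $y\in Y\setminus Z$, and let $s$ be a germ of $f_*\OO_X(K_X+jL)$ at $y$. Apply Lemma \ref{lem-approx} with $\theta=j\omega_Y$, $\psi=\log\rho+N\psi_y$, and a cut-off function supported in $Y\setminus Z$ and equal to $1$ near $y$. We obtain $\sigma\in\mathcal H_j$ such that $\|\sigma-s\|^2e^{-Nf^*\psi_y}$ is integrable near $X_y$. Near any $x_0\in X_y$, we have $e^{f^*\psi_y(x)}\leq C|x-x_0|^2$. Hence $\sigma(x_0)=s(x_0)$.

By Theorem \ref{thm-free}, the space $\mathcal H_j$ therefore has no base points. By Baire's theorem, there is an element of $\mathcal H_j$ which does not vanish identically on any irreducible component of a given analytic subset of $X$. Using this $N+1$ times, we find $N+1$ elements of $\mathcal H_j$ with no common zeros. For $j=k$, we add finitely many elements which embed $X_{y_0}$. Let $\mathcal A_j$ be the free $\OO_Y$-module on these sections. In order to apply Lemma \ref{lem-glue}, it remains to show that they have finite energy.
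\end{step}

\begin{step}[The energy estimate]
Let $s_0,\dots,s_p\in\mathcal H_j$ have no common zeros. Put $F:=\sum_i\|s_i\|^2$ and $\eta:=j\omega-\Ric(\omega)$, so that $dd^c\log F=\Theta_s-\eta$. For $\varepsilon>0$, the convexity of $x\mapsto\log(1+e^x/\varepsilon)$ gives
\begin{equation}\label{eq-trunc}
dd^c\log\Big(1+\frac F\varepsilon\Big)\geq\frac F{F+\varepsilon}\,(\Theta_s-\eta).
\end{equation}
Take a smooth non-decreasing function $\xi$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\chi_l:=f^*\xi(\log\rho+l)$. These functions have compact support in $X$ and increase to $1$. Since $|d\rho|^2\leq C\rho$ and $f^*\omega_Y\leq\omega$, we have $dd^c\chi_l\leq C(f^*\rho)^{-1}\omega$ with $C$ independent of $l$. Moreover, $dd^c\chi_l$ vanishes outside $X_l:=\{f^*\rho\leq e^{1-l}\}$.

Multiply \eqref{eq-trunc} by $\chi_l\,\omega^{N-1}$ and integrate by parts. Since $0\leq\log(1+F/\varepsilon)\leq F/\varepsilon$, we get
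$$
\int_X\chi_l\frac F{F+\varepsilon}\,\Theta_s\wedge\omega^{N-1}
\leq\int_X(\eta\wedge\omega^{N-1})^++\frac C\varepsilon\int_{X_l}\frac F{f^*\rho}\,\omega^N .
$$
The last integral tends to $0$ as $l\to\infty$, because $s_i\in\mathcal H_j$. Letting $l\to\infty$ and then $\varepsilon\to0$, we obtain
$$
\int_X\Theta_s\wedge\omega^n\wedge f^*\omega_Y^{m-1}\leq\int_X\Theta_s\wedge\omega^{N-1}
\leq\int_X\Big(j+\frac1N\Scal(\omega)^-\Big)\omega^N<\infty .
$$
Thus $s$ has finite energy. \qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-thullen}]
The proof has four steps. The first proves (1), and the other three reduce (2) to the first.

\setcounter{step}{0}
\begin{step}[Automatic finiteness]\label{step-auto}
Let $(L,h)$ be any line bundle as in Setting \ref{setup} with $r\geq1$. We claim that $\Eb$ is coherent and that its local generators have finite energy.

On small balls, the normalized currents $T$ are positive, and any two of them differ by a smooth closed form. Lemma \ref{lem-propagate} and Theorem \ref{thm-coherent} show that $\Eb$ is coherent. If $s$ and $s'$ are two systems of local generators of $\Eb$, then $\log(|s'|^2/|s|^2)$ is bounded over compact subsets of their common domain in $Y$. Hence $f_*(\Theta_{s'}\wedge\omega^n)-f_*(\Theta_s\wedge\omega^n)$ is locally $dd^c$ of a bounded function. A second application of Lemma \ref{lem-propagate} proves the claim.

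Conclusion (1) now follows from Lemma \ref{lem-glue}, as in the proof of Theorem \ref{thm-local}.
\end{step}

\begin{step}[A positive current on the base]
Let $\omega$ be an arbitrary K\"ahler form on $X$, and let $M$ be as in Definition \ref{def-ext} (2). The bundle $M$ need not have any positivity in the directions of the base, so we have to modify it.

Put $\mathcal F:=f_*M$, $l:=\operatorname{rank}\mathcal F$ and $\Lambda:=\det\mathcal F$. Fix smooth metrics on $M$ and $\Lambda$, with Chern forms $\alpha$ and $\lambda$. Let $Y_0\subset Y^\circ$ be a dense Zariski open set over which $f$ is smooth and $\mathcal F$ is locally free and commutes with base change. Put $X_0:=f^{-1}(Y_0)$ and $\vartheta:=V^{-1}f_*(\alpha\wedge\omega^n)$.

For a local frame $e$ of $\mathcal F|_{Y_0}$, the section $D:=D_e/(e_1\wedge\cdots\wedge e_l)$ of $\bigotimes_j\pr_j^*M\otimes\Lambda^{-1}$ does not depend on $e$. Define functions on $X_0$ and $Y_0$ by
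$$
a(x):=\frac1{V^{l-1}}\int_{X_{f(x)}^{l-1}}\log\|D(x,x_2,\dots,x_l)\|^2\bigwedge_{j\geq2}\pr_j^*\omega^n,
\qquad b:=\langle\log\|D\|^2\rangle .
$$
The argument of Lemma \ref{lem-mean} shows that
\begin{align*}
P&:=\alpha-f^*\lambda+(l-1)f^*\vartheta+dd^ca\geq0\quad\text{on }X_0,\\
Q&:=l\vartheta-\lambda+dd^cb\geq0\quad\text{on }Y_0 .
\end{align*}

Let $B\Subset Y^\circ$ be a sufficiently small ball around a given point. Choose generically independent sections $e_1,\dots,e_l$ of $\mathcal F$ near $\overline B$. Let $\kappa$ be the holomorphic function representing $e_1\wedge\cdots\wedge e_l$ in a frame of $\Lambda$. Then $a+f^*\log|\kappa|^2$ and $b+\log|\kappa|^2$ are bounded above over $B$. Over $B$, we also have $\vartheta\leq Cf_*\omega^{n+1}$, and $f_*\omega^{n+1}$ is a closed positive current on $Y^\circ$. Hence there is a psh function $\mu\leq0$ on $B$ with $dd^c\mu\geq l\vartheta-\lambda$.

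The function
$$
\tilde b:=b+\log|\kappa|^2+\mu
$$
is bounded above and satisfies $dd^c\tilde b\geq Q$ on $B\cap Y_0$. It thus extends to a psh function on $B$, so $Q$ has finite mass along $Y^\circ\setminus Y_0$. By Theorem \ref{thm-current} (1) and Lemma \ref{lem-propagate}, the current $Q$ extends to a closed positive current on $Y^\circ$ with finite mass along $Z$. Replace $Y_0$ by $Y_0\setminus Z$, and $X_0$ accordingly. By Theorem \ref{thm-current} (1) again, we can then write
$$
Q=\theta_0+dd^c\tau\quad\text{on }Y_0,
$$
where $\theta_0$ is a smooth form on $Y$ and $\tau$ is a quasi-psh function on $Y$.
\end{step}

\begin{step}[A semi-positive line bundle on $X$]
Put $\varphi:=la+(l-1)f^*(\tau-b)$ and $\theta:=-(l-1)\theta_0$. The definitions of $P$ and $Q$ give
\begin{equation}\label{eq-newbundle}
l\alpha-f^*\lambda+dd^c\varphi=lP+f^*\theta\geq f^*\theta\quad\text{on }X_0 .
\end{equation}
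Over a ball $B$ as above, the function $\gamma:=f^*(l\log|\kappa|^2+(l-1)\tilde b)$ is psh, and $\varphi+\gamma$ is locally bounded above. So $\varphi+\gamma$ extends to a quasi-psh function on $f^{-1}(B)$. It follows that $\varphi\in L^1_{\rm loc}(X)$ and that $dd^c\varphi$ is locally a difference of closed positive currents.

By Theorem \ref{thm-current} (1) and the support theorem, the part of $dd^c\varphi$ carried by $X\setminus X_0$ is a locally finite sum $\sum_ic_i[E_i]$. Here the $E_i$ are the divisorial components of $X\setminus X_0$ and the $c_i$ are real numbers. Choose integers $a_i\geq-c_i$, and put
$$
L:=lM-f^*\Lambda+\sum_ia_iE_i .
$$
Let $h$ be the product of three factors: the smooth metric on $lM-f^*\Lambda$, the weight $e^{-\varphi}$, and the canonical singular metric of $\sum_ia_iE_i$. By \eqref{eq-newbundle}, we have $c_1(L,h)\geq f^*\theta$ on the whole of $X$.
\end{step}

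\begin{step}[Conclusion]
Let $e$ be a local frame of $\mathcal F|_{Y_0}$. For a unit vector $\zeta\in\C^l$, the determinant $\det(\zeta,e(x_2),\dots,e(x_l))$ is a non-zero holomorphic section on $X_y^{l-1}$. It varies continuously with $(y,\zeta)$, so the mean of the logarithm of its norm is continuous in $(y,\zeta)$. By compactness of the unit sphere, we have $a=\log\sum_i\|e_i\|^2+O(1)$ locally over $Y_0$. The function $\tau-b$ is smooth on $Y_0$, because its $dd^c$ is smooth. Thus
$$
\varphi=l\log\sum_i\|e_i\|^2+O(1)\quad\text{locally over }Y_0 .
$$

Over a ball relatively compact in $Y_0$, take a log resolution $X'\to X$ of the base ideal of the $e_i$. Let $f'$ be the induced map and $M'$ be the moving part of $M$. Over this ball, the direct image $\E$ attached to $(kL,h^k)$ is isomorphic to $f'_*\OO_{X'}(K_{X'}+klM')$. The bundle $M'$ is big on the general fiber, so $f'_*\OO_{X'}(K_{X'}+jM')\neq0$ for some $j$. Choose $k$ with $kl>j$. Multiplying a non-zero section by the sections of $M'$, we see that $X\dashrightarrow\PP(\E)$ is bimeromorphic onto its image $A$.

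By Step \ref{step-auto} and Theorem \ref{thm-closure}, the closure of $A$ in $\PP(\Eb)$ is analytic. Its normalization is a projective bimeromorphic extension of $f$. \qedhere
\end{step}
\end{proof}

\section{On fibrations of general type}\label{Sec-4}

We now prove Corollary \ref{cor-gt} by applying Theorem \ref{thm-mass} to relative pluri-canonical bundles. The singular weight $\varphi$ allowed in that theorem comes from the relative Bergman kernel.

\begin{proof}[Proof of Corollary \ref{cor-gt}]
Choose $k\geq2$ such that $X\dashrightarrow\PP(f_*\OO_X(kK_{X/Y}))$ is bimeromorphic onto its image. Let $B^{-1}$ be the $k$-th Bergman kernel metric on $kK_{X/Y}$. Over a dense Zariski open set, it is given by
$$
B|_{X_y}=\sup_{s\in\mathcal B_y}|s|^2,\quad\text{where }\
\mathcal B_y:=\Big\{s\in H^0(X_y,kK_{X_y})\ \Big|\ \int_{X_y}|s|^{2/k}\leq1\Big\}.
$$
It has semi-positive curvature on $X$ by \cite{BP08, Cao17} (see also \cite{Wan21}). Put $L:=(k-1)K_{X/Y}$ and $h:=B^{-(k-1)/k}$.

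Let $h_0$ be the smooth metric on $L$ defined by the relative volume form $\mu:=\omega^N/f^*\omega_Y^m$. Then
$$
\eta=-k\Ric(\omega)+(k-1)f^*\Ric(\omega_Y)\quad\text{and}\quad
\varphi=(k-1)\log\frac{B^{1/k}}\mu .
$$
Condition $(a)$ of Theorem \ref{thm-mass} holds by assumption.

To check $(b)$, choose a basis $s_1,\dots,s_l\in\mathcal B_y$ of $H^0(X_y,kK_{X_y})$ whose determinant has maximal absolute value. By Cramer's rule, every $s\in\mathcal B_y$ is a combination $\sum_ia_is_i$ with $|a_i|\leq1$. Since $2/k\leq1$, it follows that $B^{1/k}\leq\sum_i|s_i|^{2/k}$. As $\mu\geq\omega^n$ on $X_y$, Jensen's inequality gives
$$
\frac1V\int_{X_y}\log\frac{B^{1/k}}\mu\,\omega^n\leq\log\Big(\frac1V\int_{X_y}B^{1/k}\Big)\leq\log\frac lV .
$$
This proves $(b)$.

By Theorems \ref{thm-mass} and \ref{thm-coherent}, the sheaf $\Eb$ is coherent and its local generators have finite energy. For $s\in\mathcal B_y$, we have $|s|^2B^{-(k-1)/k}\leq|s|^{2/k}$. Hence $\E$ agrees generically with $f_*\OO_X(K_X+L)$, and $X\dashrightarrow\PP(\E)$ is bimeromorphic onto its image. By Theorem \ref{thm-closure}, the closure of this image in $\PP(\Eb)$ is analytic. Its normalization is the required extension.
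\end{proof}

\appendix
\section{}\label{appendix}

We collect four examples concerning the hypotheses. In the first two, $Y=\PP^1$, $\omega_Y=\omega_{\FS}$ and $Z=\{\infty\}$. A fibration over $\C$ with infinitely many singular fibers has no extension over $\PP^1$.

\begin{exam}[Finite volume is not enough]
Let $\pi\colon X\to\C\times\PP^1$ be the double cover
$$
w^2=x_1^4+x_1x_0^3+e^tx_0^4 .
$$
The branch curve is smooth, so $X$ is smooth. The critical values of $x^4+x$ are non-zero, so $f\colon X\to\C$ has infinitely many singular fibers.

The Chern form $\omega_0:=\pi^*(2\omega_Y+\omega_{\FS})$ has finite volume. It degenerates only along $\{w=0\}$, in a direction on which $dw\neq0$. Take functions $\chi_j\in C_c^\infty(\C)$ such that the sets $\{\chi_j\neq0\}$ form a locally finite cover of $\C$. Regard $w$ as a section of the Hermitian line bundle $\pi^*\OO(2)$. The Cauchy--Schwarz inequality gives
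$$
dd^c(\chi_j^2\|w\|^2)\geq\frac{\sqrt{-1}}{4\pi}\chi_j^2\{D'w,D'w\}-C_j\omega_0 .
$$
Hence, for sufficiently small $\varepsilon_j>0$, the form $\omega:=\omega_0+dd^c\sum_j\varepsilon_j\chi_j^2\|w\|^2$ is a Hodge metric of finite volume with $\omega\geq\frac12\omega_0\geq f^*\omega_Y$.
\end{exam}

\begin{exam}[The curvature condition is not enough]
Let $C$ be an elliptic curve, and let $X_1$ be the blow-up of $C\times\PP^1$ at a point. Fix a Hodge metric on $X_1$. Put $X:=(X_1\times_C\C)\times\PP^l$, where $\C\to C$ is the universal cover, and give $X$ the product metric $\omega$. After replacing the metric on $X_1$ by a multiple, we have $\omega\geq f^*\omega_Y$. The Fubini--Study metric of $\PP^l$ has scalar curvature $l(l+1)$, so $\Scal(\omega)>0$ for large $l$. However, $X\to\C$ has infinitely many singular fibers.
\end{exam}

In the last two examples, $Y=\C^2$ and $Y^\circ=\C^2\setminus\{0\}$.

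\begin{exam}[The K\"ahler assumption is needed]
Let $F$ be the line bundle on $Y^\circ$ with transition function $\exp(1/(t_1t_2))$. It is non-trivial on every punctured ball around $0$. It has no non-zero meromorphic section there, since the divisor of such a section would extend to the ball and would be principal.

The $\PP^1$-bundle $f\colon X=\PP(\OO\oplus F)\to Y^\circ$ is projective. Suppose that it had a bimeromorphic extension $\overline X$, which we may take to be smooth near the fiber over $0$. The coherent sheaf $\bar f_*\OO(-K_{\overline X})$ has rank three. Its sections near $0$ would give meromorphic sections generically spanning $f_*\OO(-K_X)\cong F\oplus\OO\oplus F^{-1}$. This is a contradiction.
\end{exam}

\begin{exam}[A K\"ahler metric gives only a bimeromorphic extension]
Let $y_j\in Y^\circ$ be distinct points tending to $0$. Let $X$ be the blow-up of $Y^\circ\times\PP^1$ at the points $(y_j,0)$. Then $X\to Y^\circ$ is projective. Giving the exceptional divisors sufficiently small sizes, we see that $X$ is K\"ahler. For an extension $\bar f$, the set $\{y\mid\dim\bar f^{-1}(y)\geq2\}$ would be analytic in $\C^2$. This is impossible, since its intersection with $Y^\circ$ is $\{y_j\}_j$.
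\end{exam}

\end{document}
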